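\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.72,0.74}]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}

\title[A comparison principle between SHF and GMC]{A Comparison Principle between the Critical 2d Stochastic Heat Flow and Gaussian Multiplicative Chaos}
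\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Critical 2d Stochastic Heat Flow (SHF) is not a Gaussian multiplicative chaos (GMC). We prove that it can nevertheless be replaced by an explicit log-log correlated GMC inside expectations, at the cost of a bounded factor. This holds for every positive functional of its masses with three bounded logarithmic derivatives. No convexity is required, and the factor does not depend on the test functions or on their number. We prove the same for the mollified stochastic heat equation, uniformly from the subcritical regime to the critical window, with a factor that tends to one below the window. As applications we obtain sharp mixed moments of all real orders, two-sided local limit estimates in the large deviation range, the Laplace functional of the critical KPZ equation up to a bounded factor, and the critical logarithmic dimension $1/2$ for survival from singular initial data. The proof uses an interpolation between the equation and a GMC, together with an explicit corrector for its three-replica remainder.
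\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}

The Critical 2d Stochastic Heat Flow was constructed by Caravenna, Sun and Zygouras \cite{CSZ23a} from directed polymers. Tsai \cite{Tsa24} showed that it is also the limit of the mollified stochastic heat equation. Its relation to Gaussian multiplicative chaos \cite{Kah85,RV14} has been a recurring question. Below the critical window, point values of the solution are asymptotically log-normal \cite{CSZ17}. In the window, the two-point function is that of a GMC with a log-log correlated field, up to constants. However, the SHF is not a GMC \cite{CSZ23b}, and its renormalized logarithm is not Gaussian \cite{BCC26}.

Several recent works show that the mass of one small ball still behaves like a log-normal variable. Its integer moments were studied in \cite{LZ24}, its fractional moments in \cite{BTZ26,Hua26}, and its size-biased law in \cite{GN26}. Its logarithm satisfies a central limit theorem \cite{GT26}. Liu and Xie \cite{LX26} determined all its real moments up to constants. They used Gaussian convexity for one direction, and a collision-diagram expansion and the block decomposition of \cite{GT26} for the other. Their estimates are a key input in the construction of the Critical 2D KPZ Process \cite{BCC26}.

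The convexity inequality of \cite{LX26} concerns powers of a single mass, and it is one-sided. Questions on the geometry of the SHF involve several masses at once, test measures spread over many scales, and functionals other than powers. For GMC, such questions are treated with the Cameron--Martin formula and Kahane's comparison inequality, neither of which has been available for the SHF as a measure on the plane. (The conditional GMC structure of \cite{CT25} lives on path space and compares two SHFs.)

This paper proves a two-sided comparison between the SHF and a GMC that covers all these situations. It reduces estimates up to constants for the SHF to Gaussian computations. In particular, the local moment theorem of \cite{LX26} is the case of one ball and one power.

\subsection{Main results}

\subsubsection{The comparison principle}
Fix a smooth probability density $\varrho$ on $\R^2$ supported in $B(0,1/2)$. Set $R(x):=\int\varrho(x+y)\varrho(y)\,\dd y$ and $R_\eps:=\eps^{-2}R(\cdot/\eps)$. Let $\xi_\eps$ be a Gaussian noise, white in time, with spatial covariance $R_\eps$. The solution of
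\[
\partial_tu=\tfrac12\Delta u+\beta u\,\xi_\eps,\qquad u_0=f,
\]
started from a finite positive measure $f\neq0$, is the measure
\begin{equation}\label{eq:FK}
u_t(f;\chi)=\int f(\dd x)\,\mathrm E_x\Big[e^{\beta\int_0^t\xi_\eps(\dd\sigma,X_\sigma)-\frac12\beta^2R_\eps(0)t}\chi(X_t)\Big],
\end{equation}
where $X$ is a Brownian motion. We write $Z_t^\eps(f):=u_t(f;1)$ for the partition function. We allow all couplings up to the critical window: for a fixed $\theta_0\ge0$,
\begin{equation}\label{eq:range}
0<\eps\le1,\qquad 0<\beta\le1,\qquad \frac{4\pi}{\beta^2}\ge\log\eps^{-2}-\theta_0 .
\end{equation}
The distance to the window is measured by
\begin{equation}\label{eq:Lambda}
\Lambda:=\max\Big\{1,\ \frac{4\pi}{\beta^2}-\log\eps^{-2}\Big\}.
\end{equation}

Next we define the chaos. Set
\begin{equation}\label{eq:kernel}
\psi(s):=\Lambda+\log\Big(1+\frac1s\Big),\qquad
\cK_{t,\eps}(x):=\log\frac{\psi(|x|^2+\eps^2)}{\psi(|x|^2+\eps^2+t)} .
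\end{equation}
This kernel is positive definite (Lemma~\ref{lem:kernel}). If $\varphi$ is a centred Gaussian field with covariance $\cK_{t,\eps}(x-y)$, we put
\[
M_{t,\eps}(f):=\int e^{\varphi(x)-\frac12\cK_{t,\eps}(0)}f(\dd x).
\]
For $f\in L^1\cap L^\infty$, this is a martingale as $\eps\downarrow0$ with $\Lambda$ fixed. Its limit $M_t(f)$ is the GMC with kernel $\cK_{t,0}(x)\sim\log\log(1/|x|)$.

For a probability vector $\pi=(\pi_1,\dots,\pi_n)$, define
\begin{equation}\label{eq:polya}
\omega(i_1,\dots,i_m):=\frac1{m!}\prod_{a=1}^m\big(\pi_{i_a}+\#\{b<a:\ i_b=i_a\}\big).
\end{equation}
This is the law of the first $m$ draws from a P\'olya urn, and it is exchangeable \cite{BM73}.

\begin{definition}\label{def:moderate}
Let $K\ge1$. A $C^3$ function $\Phi:(0,\infty)^n\to(0,\infty)$ is \emph{$K$-moderate} if, for some probability vector $\pi$ and all $m\in\{1,2,3\}$,
\[
y_{i_1}\cdots y_{i_m}\,\big|\partial_{i_1}\cdots\partial_{i_m}\Phi(y)\big|\le K\,\omega(i_1,\dots,i_m)\,\Phi(y).
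\]
\end{definition}

For fixed $n$, this only asks that the left side be bounded by a multiple of $\Phi$. Examples are $y^p$ for $p\in\R$, $y/(1+y)$, and $1/\cosh(m\log(y/y_0))$. The weights $\omega$ make the definition dimension-free. For instance, $\prod_iy_i^{p_i}$ is $6(1+P)^3$-moderate with $P=\sum_i|p_i|$, as one sees by taking $\pi_i=|p_i|/P$.

\begin{theorem}[Comparison for the mollified equation]\label{thm:SHE}
There is $C=C(K,\theta_0,\varrho)$ such that the following holds. For all $\eps,\beta$ satisfying \eqref{eq:range}, all $t>0$ and $n\ge1$, all non-zero finite positive measures $f_1,\dots,f_n$, and all $K$-moderate $\Phi$,
\begin{equation}\label{eq:main}
\left|\log\frac{\E\,\Phi\big(Z_t^\eps(f_1),\dots,Z_t^\eps(f_n)\big)}{\E\,\Phi\big(M_{t,\eps}(f_1),\dots,M_{t,\eps}(f_n)\big)}\right|\le\frac{C(1+t)}{\Lambda}.
\end{equation}
\end{theorem}

In the subcritical regime $\beta^2=4\pi\hat\beta^2/\log\eps^{-2}$ with $\hat\beta<1$, the error is $O(1/\log\eps^{-1})$, and $e^{\cK_{t,\eps}(0)}\to(1-\hat\beta^2)^{-1}$, in agreement with \cite{CSZ17}. The error also vanishes throughout the quasi-critical regime $1\ll\Lambda\ll\log\eps^{-1}$. In the critical window it stays bounded.

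We use the normalization of the SHF from \cite{Tsa24}. For an explicit constant $c_\varrho$, let
\begin{equation}\label{eq:window}
\beta_\eps^2:=\frac{2\pi}{|\log\eps|}+\frac{\pi(\theta+c_\varrho)}{|\log\eps|^2}.
\end{equation}
By \cite[Proposition~1.5]{Tsa24}, the fundamental solutions, viewed as measures on $\R^2\times\R^2$, converge in law in the vague topology to the SHF $\sZ^\theta_{0,t}$. Write $\sZ_t^\theta(f):=\int f(x)\,\sZ^\theta_{0,t}(\dd x,\dd y)$. Whenever we deal with the window \eqref{eq:window}, the kernel \eqref{eq:kernel} is taken with $\Lambda=\Lambda_\theta:=\max\{1,-\theta\}$.

\begin{theorem}[Comparison for the SHF]\label{thm:SHF}
There is $C=C(K,\theta_0)$ such that, for all $\theta\le\theta_0$, $t>0$, $n\ge1$, all non-zero non-negative $f_1,\dots,f_n\in L^1\cap L^\infty$, and all $K$-moderate $\Phi$,
\[
\left|\log\frac{\E\,\Phi\big(\sZ_t^\theta(f_1),\dots,\sZ_t^\theta(f_n)\big)}{\E\,\Phi\big(M_t(f_1),\dots,M_t(f_n)\big)}\right|\le\frac{C(1+t)}{\Lambda_\theta}.
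\]
\end{theorem}

\begin{remark}
The right side cannot be replaced by zero for any GMC, by \cite{CSZ23b}. The constant must depend on $K$, because the moments of the SHF grow doubly exponentially in the order \cite{GN25}, while those of $M_t(f)$ grow much more slowly. Thus our results say nothing about moments of diverging order, for which see \cite{GN25,LW26}. We also do not construct a coupling of the two measures, and we treat only the flat terminal condition.
\end{remark}

\subsubsection{Applications}
Set $\ell(r):=1+\log_+(1/r)$, and let $\mathcal U_{x,r}$ be the uniform probability density on $B(x,r)$. The first application says that the masses of small balls are jointly log-normal up to constants, for every configuration of the centres.

\begin{corollary}[Mixed real moments]\label{cor:balls}
Fix $t>0$ and $\theta\in\R$. For $r\in(0,1]$, $x_1,\dots,x_n\in\R^2$ and $K$-moderate $\Phi$,
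\begin{equation}\label{eq:balls}
\E\,\Phi\big((\sZ_t^\theta(\mathcal U_{x_i,r}))_{i\le n}\big)\asymp\E\,\Phi\big((M_{t,r}(\delta_{x_i}))_{i\le n}\big),
\end{equation}
with constants depending only on $K,\theta,t$. In particular, for real $p_1,\dots,p_n$,
\begin{equation}\label{eq:mixed}
\E\prod_{i=1}^n\sZ_t^\theta(\mathcal U_{x_i,r})^{p_i}\asymp\prod_{i}\ell(r)^{p_i(p_i-1)/2}\prod_{i<j}\ell\big(|x_i-x_j|\vee r\big)^{p_ip_j},
\end{equation}
with constants depending only on $\theta$, $t$ and an upper bound for $\sum_i|p_i|$.
\end{corollary}

For $n=1$, \eqref{eq:mixed} is \cite[Theorem~1.8]{LX26}. For $p_i=1$ and $r\downarrow0$, it gives, up to constants, the product form of the correlation functions conjectured in \cite{CSZ23b}.

Since $\Phi$ need not be convex or monotone, we can also estimate probabilities. The next result complements the central limit theorem of \cite{GT26}. It holds on intervals of bounded length and in the whole range of large deviations.

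\begin{corollary}[Local limit estimate]\label{cor:LLT}
Fix $t,\kappa>0$ and $\theta\in\R$. There is $A>0$ such that, whenever $v:=\log\ell(r)\ge1$ and $|y|\le\kappa v$,
\[
\mathbb P\Big(\big|\log\sZ_t^\theta(\mathcal U_{0,r})+\tfrac v2-y\big|\le A\Big)\asymp\frac1{\sqrt v}\,e^{-y^2/(2v)},
\]
with constants depending only on $t,\kappa,\theta$.
\end{corollary}

By time reversal, the field $h(x):=\log Z_t^\eps(\delta_x)$ has the law of the Cole--Hopf solution of the mollified KPZ equation at time $t$ with flat initial data. Since Theorem~\ref{thm:SHE} is dimension-free, it applies to this whole field.

\begin{corollary}[Laplace functional of the KPZ equation]\label{cor:KPZ}
Assume \eqref{eq:range}. For every signed measure $\chi$ of total variation at most $P$,
\[
\Big|\log\E\,e^{\int h\,\dd\chi}+\tfrac12\cK_{t,\eps}(0)\,\chi(\R^2)-\tfrac12\iint\cK_{t,\eps}(x-y)\,\chi(\dd x)\chi(\dd y)\Big|\le\frac{C(1+t)}\Lambda ,
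\]
where $C=C(P,\theta_0,\varrho)$.
\end{corollary}

Thus, in the critical window, $\int(h+\frac12\log\ell(\eps))\,\dd\chi$ has all exponential moments bounded in $\eps$ as soon as $\iint\log\ell(|x-y|)\,|\chi|(\dd x)|\chi|(\dd y)<\infty$. For lattice polymers and smooth $\chi$, convergence of the centred field is proved in \cite{BCC26}.

The last application concerns initial data that are singular at all scales.

\begin{corollary}[Singular initial data]\label{cor:singular}
Let $\beta=\beta_\eps$, $t>0$, and let $f$ be a non-zero finite positive measure. As $\eps\downarrow0$:
\begin{enumerate}
\item $Z_t^\eps(f)\to0$ in probability if and only if $M_{t,\eps}(f)\to0$. The family $Z_t^\eps(f)$ is uniformly integrable if and only if $M_{t,\eps}(f)$ is.
\item If $f(B(x,r))\le C\ell(r)^{-\alpha}$ for all $x,r$ and some $\alpha>1/2$, then $Z_t^\eps(f)$ is bounded in $L^p$ for $1<p<\min\{2\alpha,2\}$.
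\item If $f$ is carried by a set of zero Hausdorff measure for the gauge $\ell(r)^{-\alpha}$, for some $\alpha\in(0,1/2)$, then $Z_t^\eps(f)\to0$ in probability.
\end{enumerate}
\end{corollary}

The second moment is bounded exactly when $\iint\ell(|x-y|)f(\dd x)f(\dd y)<\infty$. So the second moment method would place the threshold at $\alpha=1$, and the solution in fact survives from some sets of zero logarithmic capacity.

\subsection{Main ideas of the proofs}

\subsubsection{Interpolating between the equation and a chaos}
Take $n=1$. We run the equation up to time $\sigma$, and replace the remaining time $\tau=t-\sigma$ by an independent Gaussian field $\varphi_\tau$ with a covariance $\Gamma_\tau$ of our choice. Let $\mu=e^{\varphi_\tau-\Gamma_\tau(0)/2}u_\sigma$, and let $Y$ be its total mass. Proposition~\ref{prop:interp} gives
\begin{equation}\label{eq:idea}
\frac{\dd}{\dd\sigma}\E\,\Phi(Y)=\frac12\E\Big[\Phi''(Y)\iint\cE(x-y)\,\mu(\dd x)\mu(\dd y)+\Phi'''(Y)\int|\nabla\Gamma_\tau*\mu|^2\,\dd\mu\Big],
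\end{equation}
where
\begin{equation}\label{eq:E}
\cE:=-\partial_\tau\Gamma_\tau+\Delta\Gamma_\tau+|\nabla\Gamma_\tau|^2+\beta^2R_\eps .
\end{equation}
The equation $\cE=0$ says that $e^{\Gamma_\tau}$ evolves like the two-point function. If it holds, the singular interaction $\beta^2R_\eps$ disappears for every $\Phi$ at once, and only a three-replica term is left. That term has the sign of $\Phi'''$, which is consistent with the strict moment inequalities of \cite{CSZ23b}.

The interpolation builds on Kahane's formula \cite{Kah85}. For $\Phi(y)=y^N$ with $N$ an integer, it amounts to conjugating the $N$-particle generator by a Jastrow product \cite{Jas55}; ground state transforms of the planar delta-Bose gas are studied in \cite{Che25}. The closest use of Gaussian integration by parts that we know is the proof by Gu and Quastel \cite{GQ24} that Brownian motion is invariant for the one-dimensional KPZ equation.

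\subsubsection{Absorbing the remainder}
The three-replica term is unbounded. Its kernel is at most $k(x_1-x_2)k(x_1-x_3)$, where $k(x)\approx1/(|x|\log(1/|x|))$. We cannot bound this by $k(x_1-x_2)^2$, which is as strong as the critical interaction itself. But the product is a much weaker potential for three particles: it is dominated by minus the Laplacian of a small bounded function $D$.

We therefore multiply $\Phi$ by $1\pm\lambda\av D$, where $\av D$ is the average of $D$ over three replicas. The Laplacian of the corrector absorbs the remainder, and Gr\"onwall's inequality concludes. This is a version of Khasminskii's argument \cite{Kha59} that does not need an integer number of particles. Two further correctors absorb $\cE$. They are needed because $\Gamma_\tau$ must be positive definite, so we solve $\cE=0$ only approximately.

\subsection{Structure of the paper}
Section~\ref{sec:interp} contains the interpolation formula, and Section~\ref{sec:prelim} collects facts on the log-log kernel. Theorem~\ref{thm:SHE} is proved in Section~\ref{sec:proof}. Theorem~\ref{thm:SHF} and the corollaries are proved in Section~\ref{sec:appl}.

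\medskip\noindent\textbf{Notation.} We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\varrho$, and $a\lesssim_Kb$ if $C$ may also depend on $K$. For a function $q$ on $\R^2$ and points $x_1,x_2,\dots$, we write $q_{ab}:=q(x_a-x_b)$.

\section{Moderate functionals and the interpolation formula}\label{sec:interp}

\subsection{Bounded changes of covariance}
The case $m=1$ of Definition~\ref{def:moderate} and Jensen's inequality give, for the coordinatewise product $yz$,
\begin{equation}\label{eq:growth}
\frac1{N(z)}\le\frac{\Phi(yz)}{\Phi(y)}\le N(z),\qquad N(z):=\sum_i\pi_i\big(z_i^K+z_i^{-K}\big).
\end{equation}
An average of log-normal variables with mean one and bounded variance has finite moments of all real orders, again by Jensen's inequality. So both expectations in \eqref{eq:main} are finite.

\begin{lemma}\label{lem:kahane}
Let $\varphi^0,\varphi^1$ be continuous centred Gaussian fields on $\{1,\dots,n\}\times\R^2$ with bounded covariances. Set $Y_i^j:=\int e^{\varphi^j(i,x)-\frac12\operatorname{Var}\varphi^j(i,x)}f_i(\dd x)$. Suppose that the covariances differ by at most $\eta$ on $\bigcup_i\{i\}\times\operatorname{supp}f_i$. Then, for $K$-moderate $\Phi$,
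\[
\big|\log\E\,\Phi(Y^1)-\log\E\,\Phi(Y^0)\big|\le K\eta/2 .
\]
\end{lemma}

\begin{proof}
Take the fields independent and define $Y^s$ from $\sqrt{1-s}\,\varphi^0+\sqrt s\,\varphi^1$. Gaussian integration by parts, as in \cite{Kah85}, gives
\[
\Big|\frac{\dd}{\dd s}\E\,\Phi(Y^s)\Big|\le\frac\eta2\sum_{i,j}\E\big[Y_i^sY_j^s\,|\partial_i\partial_j\Phi(Y^s)|\big]\le\frac{K\eta}2\,\E\,\Phi(Y^s).\qedhere
\]
\end{proof}

By conditioning, the lemma also applies to random measures $f_i$ independent of the fields.

\subsection{The interpolation formula}
Let $(\Gamma_\tau)_{0\le\tau\le t}$ be even positive definite functions, smooth in $(\tau,x)$ with bounded derivatives of all orders. Put $w:=\nabla\Gamma_\tau$ and define $\cE$ by \eqref{eq:E}. Let $\varphi_\tau$ be a Gaussian field with covariance $\Gamma_\tau$, independent of the noise, and let $V_\tau:=e^{\varphi_\tau-\Gamma_\tau(0)/2}$. For $\tau=t-\sigma$, define
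\[
\mu_i(\dd x):=V_\tau(x)\,u_\sigma(f_i;\dd x),\qquad Y_i:=\mu_i(\R^2).
\]
We regard $\mu=(\mu_i)_i$ as one measure in the variable $z=(i,x)$.

We consider functionals $F(\tau,\mu)$ that are finite sums of terms of the form
\[
\Psi(Y)\qquad\text{and}\qquad\Psi(Y)\int D(\tau,x_1,x_2,x_3)\,\mu_i(\dd x_1)\mu_j(\dd x_2)\mu_l(\dd x_3).
\]
Here $D$ is smooth and bounded with bounded derivatives, and $\Psi$ is $C^3$, with $\Psi$ and its derivatives bounded by polynomials in the $y_i^{\pm1}$. Let $F^{(m)}(z_1,\dots,z_m)$ be the $m$-th variational derivative in $\mu$. Define
\begin{equation}\label{eq:A}
\begin{aligned}
\cA F:={}&-\partial_\tau F+\frac12\int\Delta_{x_1}F^{(1)}\,\dd\mu+\int w_{12}\cdot\nabla_{x_1}F^{(2)}\,\dd\mu^{\otimes2}\\
&+\frac12\int\cE_{12}\,F^{(2)}\,\dd\mu^{\otimes2}+\frac12\int w_{12}\cdot w_{13}\,F^{(3)}\,\dd\mu^{\otimes3}.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:interp}
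For $0<\sigma<t$, we have $\frac{\dd}{\dd\sigma}\E F=\E[\cA F]$.
\end{proposition}

\begin{proof}
By \eqref{eq:FK}, stationarity of $\varphi_\tau$ and Jensen's inequality, the variables $Y_i^{\pm1}$ and $\int(|\nabla\varphi_\tau|^2+|\Delta\varphi_\tau|)\,\dd\mu_i$ have moments of all orders, uniformly in $\sigma,\tau\le t$. All terms below are bounded by polynomials in these variables. This justifies the use of Fubini's theorem and the differentiations under the expectation, and it shows that the stochastic integrals have mean zero.

Treat $\sigma$ and $\tau$ as independent variables, and put $H(\sigma,\tau):=\E F(\tau,V_\tau u_\sigma)$. It\^o's formula applied to \eqref{eq:FK} gives
\[
\dd u_\sigma(\chi)=\tfrac12u_\sigma(\Delta\chi)\,\dd\sigma+\beta\int\chi(x)\,u_\sigma(\dd x)\,\xi_\eps(\dd\sigma,x).
\]
Conditioning on $V=V_\tau$, we obtain
\begin{equation}\label{eq:dsigma}
\partial_\sigma H=\frac12\E\int\Delta_{x_1}\big(V(x_1)F^{(1)}(z_1)\big)\,u_\sigma(\dd z_1)+\frac{\beta^2}2\E\int(R_\eps)_{12}\,F^{(2)}\,\dd\mu^{\otimes2}.
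\end{equation}
Conditioning on $u_\sigma$ instead, Gaussian integration by parts gives
\begin{equation}\label{eq:dtau}
\partial_\tau H=\E\,\partial_\tau F+\frac12\E\int(\partial_\tau\Gamma_\tau)_{12}\,F^{(2)}\,\dd\mu^{\otimes2}.
\end{equation}

It remains to compute the first term of \eqref{eq:dsigma}. Fix $u_\sigma$. By the Cameron--Martin formula,
\[
\E\big[V(x_1)F^{(1)}(z_1;\mu)\big]=\E\big[F^{(1)}\big(z_1;e^{\Gamma_\tau(x_1-\cdot)}\mu\big)\big].
\]
Apply $\Delta_{x_1}$ to both sides, use the chain rule on the right, and then undo the shift. This shows that $\Delta_{x_1}(VF^{(1)})$ has the same expectation as $V(x_1)$ times
\begin{multline*}
\Delta_{x_1}F^{(1)}+\int\Big(2w_{12}\cdot\nabla_{x_1}F^{(2)}+\big(\Delta\Gamma_\tau+|w|^2\big)_{12}F^{(2)}\Big)\mu(\dd z_2)\\
+\iint w_{12}\cdot w_{13}\,F^{(3)}\,\mu(\dd z_2)\mu(\dd z_3).
\end{multline*}
Insert this in \eqref{eq:dsigma} and subtract \eqref{eq:dtau}.
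\end{proof}

\section{Preliminaries on the log-log kernel}\label{sec:prelim}

Let $\psi$ be as in \eqref{eq:kernel}, with any $\Lambda\ge1$. Set
\[
g:=1/\psi,\qquad c:=\log\psi,\qquad c_v(x):=c(|x|^2+v)\quad(v\ge0).
\]
Then $0<g\le1/\Lambda$, $g(0+)=0$, and direct differentiation gives
\begin{equation}\label{eq:g}
g'(s)=\frac{g(s)^2}{s(1+s)},\qquad c'(s)=-\frac{g(s)}{s(1+s)},\qquad|c''(s)|\le\frac{g(s)}{s^2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:cv}
|\nabla c_v(x)|\le\frac{2|x|\,g(|x|^2+v)}{|x|^2+v},\qquad|\nabla^2c_v(x)|+|\partial_vc_v(x)|\lesssim\frac{g(|x|^2+v)}{|x|^2+v}.
\end{equation}
For $s\le s'$ we have $\psi(s)-\psi(s')\le\log(s'/s)$, and hence
\begin{equation}\label{eq:slow}
g(s)\le g(s')\le\Big(1+\log\frac{s'}s\Big)g(s),\qquad\frac{g(s')}{\sqrt{s'}}\le\frac{2g(s)}{\sqrt s}.
\end{equation}
Finally, $|\partial_\Lambda\cK_{t,\eps}|\le1/\Lambda$. So replacing $\Lambda$ by $\Lambda'$ changes $\cK_{t,\eps}$ by at most $|\log(\Lambda'/\Lambda)|$.

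\begin{lemma}\label{lem:kernel}
For $0\le v\le v'$ and $0\le\eps\le r$, the functions $c_v-c_{v'}$, $\cK_{t,\eps}$ and $\cK_{t,\eps}-\cK_{t,r}$ are positive mixtures of centred Gaussian functions. In particular, they are non-negative and positive definite.
\end{lemma}

\begin{proof}
The function $s\psi(s)=\Lambda s+\int_0^1\frac s{s+v}\,\dd v$ is a Bernstein function, so its reciprocal is completely monotone \cite[Chapter~3]{SSV12}. Therefore $-c'(s)=(1+s)^{-1}(s\psi(s))^{-1}$ is completely monotone. Integrating, $c(s)=\log\Lambda+\int_0^\infty e^{-sq}\,m(\dd q)$ for a positive measure $m$. The three functions are the integrals of $e^{-q|x|^2}m(\dd q)$ against $e^{-qv}-e^{-qv'}$, $e^{-q\eps^2}(1-e^{-qt})$ and $(e^{-q\eps^2}-e^{-qr^2})(1-e^{-qt})$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $J$ be a smooth stationary covariance with $J(x)\le\log(1+\log(1+r^2/|x|^2))$, and let $M^J$ be the associated chaos. If $f$ is a probability density with $f\le Ar^{-2}$, then $\E\,M^J(f)^p\le C(p,A)$ for all $p\in\R$.
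\end{lemma}

\begin{proof}
For an integer $p\ge2$, H\"older's inequality bounds the moment by
\[
\iint e^{\binom p2J(x-y)}f(x)f(y)\,\dd x\,\dd y .
\]
Splitting the integral at $|x-y|=r$ shows that this is at most $C(p,A)$. For $p<0$ we use \cite[Theorem~1.1 and Lemma~2.6]{LX26}: if $\E M=1$ and $\log M$ is a weak limit of convex functions of Gaussian vectors, then $\E M^p\le(\E M^2)^{p(p-1)/2}$. This applies to $M^J(f)$, by approximating the integral with finite sums.
\end{proof}

\section{Comparison for the mollified equation}\label{sec:proof}

Let $\Lambda_*\ge2$ be a large constant, to be chosen depending only on $K$ and $\varrho$. Throughout this section, $\psi$, $g$, $c$ and $\cK$ are defined with
\[
\Lambda':=\max\{\Lambda,\Lambda_*\}
\]
in place of $\Lambda$, and we put $\delta:=1/\Lambda'$. Thus $g\le\delta$. If $\Lambda<\Lambda_*$, this changes the kernel by at most $\log\Lambda_*$. By Lemma~\ref{lem:kahane}, it is therefore enough to prove \eqref{eq:main} for the new kernel, with right side $C(1+t)\delta$.

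The mismatch between $\beta$ and the kernel is measured by
\[
L:=1+\frac{|\beta^2-4\pi g(\eps^2)|}{g(\eps^2)^2}.
\]
We claim that there is $s_0\in(0,1]$ such that
\begin{equation}\label{eq:s0}
L\,g(2s_0)\le30\,\delta,\qquad L/s_0\le C(\Lambda_*,\theta_0).
\end{equation}
Put $T:=4\pi/\beta^2\ge1$, so that $L=1+4\pi|\psi(\eps^2)-T|\,\psi(\eps^2)/T$. If $\Lambda\ge\Lambda_*$, then $0\le\psi(\eps^2)-T\le1$. Hence $L\le1+8\pi$, and we take $s_0=1$. If $\Lambda<\Lambda_*$, then $0\le\psi(\eps^2)-T\le\Lambda_*+\theta_0+1$. Hence $L\le C(\Lambda_*,\theta_0)$, and we can choose $s_0$ using $g(s)\le1/\log(1/s)$ for $s<1$. The implicit constants in $\lesssim$ and $\lesssim_K$ never depend on $\Lambda_*$, $L$ or $s_0$.

We interpolate with the covariance
\begin{equation}\label{eq:Gamma}
\Gamma_\tau:=(c_0-c_{\eps^2+\tau})*R_\eps .
\end{equation}
It is smooth with bounded derivatives. It is positive definite by Lemma~\ref{lem:kernel} and because $R_\eps$ is. For $x\in\R^2$, write
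\[
s=s(x):=|x|^2+\eps^2,\qquad k:=\frac{g(s)}{\sqrt s},\qquad G^{\mathrm{uv}}:=\frac{L\,g(s)^2\eps}{s^{3/2}},\qquad G^{\mathrm{time}}:=\frac\delta{s+\tau}.
\]
For three points, write
\[
d_{ab}:=\sqrt{s(x_a-x_b)},\qquad S:=\sum_{a<b}d_{ab}^2,\qquad W:=\frac{g(S)^2}{\sqrt S}\sum_{a<b}\frac1{d_{ab}},
\]
and
\[
G:=G^{\mathrm{uv}}_{12}+G^{\mathrm{time}}_{12}+W .
\]
If $d_{12}\le d_{13}$, then $S\le6d_{13}^2$. Since $g$ is increasing, it follows by symmetry that
\begin{equation}\label{eq:kkW}
k_{12}k_{13}\lesssim W.
\end{equation}

Let $\Phi$ be $K$-moderate, with vector $\pi$. Given $\mu$, draw labels $I_1,I_2,\dots$ according to \eqref{eq:polya}, and then independent points $x_a$ with laws $\mu_{I_a}/Y_{I_a}$. We denote the average over these \emph{replicas} by $\av\cdot$. They are exchangeable, hence conditionally i.i.d.\ by de Finetti's theorem. The Cauchy--Schwarz inequality therefore gives, for $q\ge0$,
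\begin{equation}\label{eq:CS}
\av{q_{12}k_{13}}\le\av{q_{12}^2}^{1/2}\av{k_{12}k_{13}}^{1/2}.
\end{equation}
On functions of $\tau$ and three points, define
\[
\cL:=-\partial_\tau+\frac12\sum_{a=1}^3\Delta_{x_a}+\sum_{a\ne b}w_{ab}\cdot\nabla_{x_a}.
\]

The proof rests on three lemmas, whose proofs are given in the subsections below.

\begin{lemma}\label{lem:trial}
We have $|\Gamma_0|+|\Gamma_t-\cK_{t,\eps}|\lesssim\delta$, and
\begin{gather}
|w|\lesssim k,\qquad|w-\nabla c_{\eps^2}|\lesssim\frac{\delta\eps}s+\frac{\delta\sqrt s}{s+\tau},\label{eq:w}\\
|\cE|\lesssim\delta+G^{\mathrm{uv}}+G^{\mathrm{time}}.\label{eq:Ebound}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:corrector}
There is a smooth function $D(\tau,x_1,x_2,x_3)$ with bounded derivatives such that $|D|\lesssim\delta$ and, for every $\mu$,
\[
\av{\cL D}+\tfrac15\av G\lesssim\sqrt\delta\,\av G+\frac{L\delta^2}{s_0},\qquad\sum_{a=1}^3\av{k_{a4}|\nabla_{x_a}D|}\lesssim\sqrt\delta\,\av G.
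\]
\end{lemma}

\begin{lemma}\label{lem:generator}
Put $Q:=\av{|\cE_{12}|+k_{12}k_{13}}$. Then $|\cA\Phi|\lesssim_K\Phi\,Q$, and
\[
\big|\cA(\Phi\av D)-\Phi\av{\cL D}\big|\lesssim_K\Phi\Big(\|D\|_\infty Q+\sum_{a=1}^3\av{k_{a4}|\nabla_{x_a}D|}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:SHE}]
By \eqref{eq:kkW} and \eqref{eq:Ebound}, $Q\lesssim\av G+\delta$. Lemmas~\ref{lem:corrector} and~\ref{lem:generator} then give a constant $C_1=C_1(K,\varrho)$ such that
\begin{align*}
|\cA\Phi|&\le C_1\Phi\,\big(\av G+\delta\big),\\
\cA(\Phi\av D)&\le\Phi\Big(-\big(\tfrac15-C_1\sqrt\delta\big)\av G+C_1\frac{L\delta^2}{s_0}\Big).
\end{align*}
Put $\lambda:=10C_1$. Choose $\Lambda_*$ so large that $C_1\sqrt\delta\le1/10$ and $\lambda|D|\le1/2$. This choice depends only on $K$ and $\varrho$. Define
\[
F^\pm:=\Phi(Y)\big(1\pm\lambda\av D\big).
\]
The terms containing $\av G$ now have the right sign. By \eqref{eq:s0} and $\Phi\le2F^\pm$,
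\[
\cA F^+\le C_2\delta F^+,\qquad\cA F^-\ge-C_2\delta F^-,
\]
with $C_2=C_2(K,\theta_0,\varrho)$. Proposition~\ref{prop:interp} and Gr\"onwall's inequality give
\[
\E F^+\big|_{\sigma=t}\le e^{C_2\delta t}\,\E F^+\big|_{\sigma=0},\qquad\E F^-\big|_{\sigma=t}\ge e^{-C_2\delta t}\,\E F^-\big|_{\sigma=0}.
\]
Since $|\log(F^\pm/\Phi)|\lesssim_K\delta$, the values of $\log\E\,\Phi(Y)$ at $\sigma=0$ and $\sigma=t$ differ by at most $C(1+t)\delta$.

At $\sigma=0$, $Y_i$ is the integral against $f_i$ of the chaos with covariance $\Gamma_t$. At $\sigma=t$, it is the integral against $u_t(f_i;\cdot)$ of an independent chaos with covariance $\Gamma_0$. By Lemmas~\ref{lem:kahane} and~\ref{lem:trial}, we may replace $\Gamma_t$ by $\cK_{t,\eps}$ and $\Gamma_0$ by $0$, with an error $\lesssim_K\delta$ in the logarithm. This proves \eqref{eq:main}.
\end{proof}

\subsection{Estimates on the interpolating covariance}

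\begin{proof}[Proof of Lemma~\ref{lem:trial}]
Write $\Gamma_\tau=A-\bar A$, with $A:=c_0*R_\eps$ and $\bar A:=c_{\eps^2+\tau}*R_\eps$. Recall that $R_\eps$ is a probability density supported in $B(0,\eps)$.

\textbf{Step 1: the regular part.} If $|y-x|\le\eps$, then $|y|\lesssim\sqrt s$, and $|y|^2+\eps^2+\tau$ is comparable to $s+\tau$. So \eqref{eq:cv} and \eqref{eq:slow} give
\begin{equation}\label{eq:Abar}
|\bar A-c_{\eps^2+\tau}|\lesssim\delta,\qquad|\nabla\bar A|\lesssim\frac{g(s+\tau)\sqrt s}{s+\tau}\lesssim k,\qquad|\Delta\bar A|+|\partial_\tau\bar A|\lesssim\frac\delta{s+\tau}.
\end{equation}
Also $0\le c_0-c_{\eps^2}\le\delta\log(1+\eps^2/|x|^2)$, and the convolution of the right side with $R_\eps$ is $\lesssim\delta$. Hence $|A-c_{\eps^2}|\lesssim\delta$. Since $\cK_{t,\eps}=c_{\eps^2}-c_{\eps^2+t}$, the first claim follows.

\textbf{Step 2: the gradient.} We show that
\begin{equation}\label{eq:gradA}
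|\nabla A-\nabla c_{\eps^2}|\lesssim\frac{g(s)\,\eps}s .
\end{equation}
For $|x|\le4\eps$, both gradients are $\lesssim g(\eps^2)/\eps$, because $|\nabla c_0(y)|\le2g(|y|^2)/|y|$ is locally integrable. For $|x|>4\eps$, we have $|\nabla^2c_0|\lesssim g(s)/s$ on $B(x,\eps)$, and $|\nabla c_0(x)-\nabla c_{\eps^2}(x)|\lesssim g(s)\eps^2s^{-3/2}$ by \eqref{eq:g}. This proves \eqref{eq:gradA}. In particular $|\nabla A|\lesssim k$, and \eqref{eq:w} follows from \eqref{eq:Abar}.

\textbf{Step 3: the two-particle equation.} Since $\log|x|$ is harmonic, for $x\ne0$ we have
\[
\Delta c_0+|\nabla c_0|^2=\frac{\Delta[\psi(|x|^2)]}{\psi(|x|^2)}=\frac{4g(|x|^2)}{(1+|x|^2)^2}=:b(x)\in[0,4\delta].
\]
By \eqref{eq:g},
\begin{equation}\label{eq:flux}
\int_{B(0,r)}|\nabla c_0|^2=4\pi\int_0^{r^2}\frac{g(v)^2\,\dd v}{v(1+v)^2}=4\pi g(r^2)+O\big(r^2g(r^2)^2\big).
\end{equation}
The flux of $\nabla c_0$ through a small circle tends to zero, so the equation for $c_0$ holds on $\R^2$ in the sense of distributions. Convolving it with $R_\eps$ gives
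\[
H:=\Delta A+|\nabla A|^2+\beta^2R_\eps=b*R_\eps+\beta^2R_\eps-\Big(|\nabla c_0|^2*R_\eps-|\nabla c_0*R_\eps|^2\Big).
\]

For $|x|>4\eps$, we have $R_\eps(x)=0$. The bracket is the variance of $\nabla c_0$ under a probability measure on $B(x,\eps)$, so it is $\lesssim\eps^2g(s)^2/s^2\le G^{\mathrm{uv}}$.

For $|x|\le4\eps$, use $R_\eps(x-y)=R_\eps(x)+O(|y|\eps^{-3})$ and \eqref{eq:flux} with $r=5\eps$. Since $g(25\eps^2)=g(\eps^2)+O(g(\eps^2)^2)$, we get
\[
|\nabla c_0|^2*R_\eps(x)=4\pi g(\eps^2)R_\eps(x)+O\big(g(\eps^2)^2\eps^{-2}\big).
\]
Also $|\nabla A|^2\lesssim g(\eps^2)^2\eps^{-2}$. By the definition of $L$, we conclude in both cases that $|H|\lesssim\delta+G^{\mathrm{uv}}$.

Finally,
\[
\cE=H+\partial_\tau\bar A-\Delta\bar A+|\nabla\bar A|^2-2\nabla A\cdot\nabla\bar A .
\]
By \eqref{eq:Abar} and $|\nabla A|\lesssim\delta/\sqrt s$, the last four terms are $\lesssim G^{\mathrm{time}}$.
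\end{proof}

\subsection{Construction of the corrector}

\begin{proof}[Proof of Lemma~\ref{lem:corrector}]
We construct one corrector for each term of $G$. Write $\cL_2:=-\partial_\tau+\Delta+2w\cdot\nabla$ for the two-particle operator.

\textbf{Step 1: the term $G^{\mathrm{uv}}$.} Fix a smooth $\eta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
D^{\mathrm{uv}}(x):=L\int_s^\infty\frac{\eta(v/s_0)\,g(v)^2}{2\sqrt v(\sqrt v+\eps)}\,\dd v,\qquad\text{so that}\qquad\nabla D^{\mathrm{uv}}=-\frac{L\,\eta(s/s_0)\,g(s)^2}{\sqrt s(\sqrt s+\eps)}\,x .
\]
By \eqref{eq:g} and \eqref{eq:s0}, $0\le D^{\mathrm{uv}}\lesssim Lg(2s_0)\lesssim\delta$ and $|\nabla D^{\mathrm{uv}}|\lesssim\delta k$. We have the two identities
\[
(\Delta+2\nabla c_{\eps^2}\cdot\nabla)\,q=\psi(s)^{-2}\operatorname{div}\big(\psi(s)^2\nabla q\big),\qquad\operatorname{div}\frac x{\sqrt s(\sqrt s+\eps)}=\frac\eps{s^{3/2}}.
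\]
They give
\[
(\Delta+2\nabla c_{\eps^2}\cdot\nabla)D^{\mathrm{uv}}=-G^{\mathrm{uv}}+O(L\delta^2/s_0),
\]
where the error comes from the region $s\ge s_0$. By \eqref{eq:w} and \eqref{eq:s0}, $|w-\nabla c_{\eps^2}|\,|\nabla D^{\mathrm{uv}}|\lesssim\delta(G^{\mathrm{uv}}+G^{\mathrm{time}})$. Hence
\begin{equation}\label{eq:step1}
\cL_2D^{\mathrm{uv}}+G^{\mathrm{uv}}\lesssim\delta\big(G^{\mathrm{uv}}+G^{\mathrm{time}}\big)+L\delta^2/s_0 .
\end{equation}

\textbf{Step 2: the term $G^{\mathrm{time}}$.} Let $y:=|x|^2/(\tau+\eps^2)$ and $D^{\mathrm{time}}:=\delta/(1+y)$. Then
\[
(-\partial_\tau+\Delta)D^{\mathrm{time}}=-\frac{y^2-3y+4}{(1+y)^2}\,G^{\mathrm{time}}\le-\frac15G^{\mathrm{time}},\qquad|\nabla D^{\mathrm{time}}|\le\frac{2\delta|x|}{s+\tau}.
\]
Since $|w|\lesssim\delta/\sqrt s$, we obtain
\begin{equation}\label{eq:step2}
\cL_2D^{\mathrm{time}}+\tfrac15G^{\mathrm{time}}\lesssim\delta\,G^{\mathrm{time}},\qquad|\nabla D^{\mathrm{time}}|^2\lesssim\delta\,G^{\mathrm{time}}.
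\end{equation}

Put $D':=D^{\mathrm{uv}}+D^{\mathrm{time}}$. By the gradient bounds above, \eqref{eq:CS} and \eqref{eq:kkW},
\begin{equation}\label{eq:cross}
\av{k_{13}|\nabla D'|_{12}}\lesssim\delta\av{k_{12}k_{13}}+\av{\delta G^{\mathrm{time}}_{12}}^{1/2}\av{k_{12}k_{13}}^{1/2}\lesssim\sqrt\delta\,\av G.
\end{equation}
Since $w$ is odd,
\begin{equation}\label{eq:L23}
\cL(D'_{12})=(\cL_2D')_{12}+(w_{13}-w_{23})\cdot(\nabla D')_{12}.
\end{equation}
By exchangeability, \eqref{eq:cross} bounds the average of the last term. It also bounds $\av{k_{a4}|\nabla D'|_{12}}$ for $a=1,2$.

\textbf{Step 3: the term $W$.} Write $\bar\Delta:=\frac12\sum_a\Delta_{x_a}$. For a function of $S$ we have
\[
\bar\Delta q(S)=12q'(S)+6(S-3\eps^2)q''(S).
\]
By \eqref{eq:g}, $g''(S)\ge-g'(S)\frac{1+2S}{S(1+S)}$. Therefore
\begin{equation}\label{eq:lapg}
\bar\Delta g(S)\ge\frac{6g'(S)}{1+S}=\frac{6g(S)^2}{S(1+S)^2}\ge\frac{6g(S)^2}S-12\delta^2 .
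\end{equation}
Next let $q(S):=g(S)^2/\sqrt S$. We have $|q'|+S|q''|\lesssim g(S)^2S^{-3/2}$, $|\nabla S|\lesssim\sqrt S$, $|\nabla d_{ab}|\lesssim1$ and $\bar\Delta d_{ab}\ge1/d_{ab}$. The product rule gives an absolute constant $\gamma>0$ such that
\[
\bar\Delta\Big(q(S)\sum_{a<b}d_{ab}\Big)\ge W-\frac{6\gamma\,g(S)^2}S .
\]
Define
\[
D'':=-\gamma\,g(S)-q(S)\sum_{a<b}d_{ab}.
\]
Then $|D''|\lesssim\delta$ and, by \eqref{eq:lapg}, $\bar\Delta D''\le-W+12\gamma\delta^2$. Moreover, by \eqref{eq:slow},
\[
|\nabla D''|\lesssim\frac{\delta\,g(S)}{\sqrt S}\lesssim\delta\min_{a\ne b}k_{ab}.
\]
As $k_{ab}\le g(S)/d_{ab}$, this gives $k_{ab}|\nabla D''|\lesssim\delta W$ for distinct $a,b\le3$. With \eqref{eq:kkW} and exchangeability, we obtain
\begin{equation}\label{eq:step3}
\cL D''+W\lesssim\delta W+\delta^2,\qquad\av{k_{a4}|\nabla D''|}\lesssim\delta\av W .
\end{equation}

The function $D:=D'_{12}+D''$ has the required properties, by \eqref{eq:step1}--\eqref{eq:L23} and \eqref{eq:step3}.
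\end{proof}

\subsection{The generator on corrected functionals}

\begin{proof}[Proof of Lemma~\ref{lem:generator}]
The variational derivatives of $\Phi(Y)$ depend on the labels but not on the positions. So only the last two terms of \eqref{eq:A} contribute to $\cA\Phi$. The first claim follows from Definition~\ref{def:moderate} and $|w|\lesssim k$.

For the second claim, write $\Phi\av D=\sum_{i,j,l}\Psi_{ijl}(Y)P_{ijl}(\mu)$, where
\[
\Psi_{ijl}(y):=\frac{\omega(i,j,l)\,\Phi(y)}{y_iy_jy_l},\qquad P_{ijl}(\mu):=\int D\,\dd\mu_i\,\dd\mu_j\,\dd\mu_l .
\]
For $q\le3$ we have
\begin{equation}\label{eq:Psi}
y_iy_jy_l\,y_{m_1}\cdots y_{m_q}\big|\partial_{m_1}\cdots\partial_{m_q}\Psi_{ijl}\big|\lesssim_K\omega(i,j,l,m_1,\dots,m_q)\,\Phi .
\end{equation}
Indeed, expand by Leibniz's rule. A derivative $\partial_m$ can fall on $(y_iy_jy_l)^{-1}$ only if $m\in\{i,j,l\}$, and then the factor corresponding to $m$ in \eqref{eq:polya} is at least $1$. The remaining derivatives fall on $\Phi$. They produce factors of the form appearing in \eqref{eq:polya}, and these can only increase when further indices are placed before them.

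Now insert $\sum\Psi_{ijl}P_{ijl}$ in \eqref{eq:A}. In the first three terms, the contributions in which no derivative falls on $\Psi_{ijl}$ add up to $\Phi\av{\cL D}$. The only other contribution to these three terms is
\[
\sum_{i,j,l,m}\partial_m\Psi_{ijl}\int\sum_{a=1}^3w_{a4}\cdot\nabla_{x_a}D\ \mu_i(\dd x_1)\mu_j(\dd x_2)\mu_l(\dd x_3)\mu_m(\dd x_4).
\]
By \eqref{eq:Psi}, its absolute value is $\lesssim_K\Phi\sum_a\av{k_{a4}|\nabla_{x_a}D|}$.

In the last two terms of \eqref{eq:A}, $D$ is not differentiated. Distribute the variational derivatives between $\Psi_{ijl}$ and $P_{ijl}$, and use \eqref{eq:Psi}. Each of the boundedly many resulting sums is $\lesssim_K\Phi\|D\|_\infty$ times $\av{|\cE_{ab}|}$ or $\av{k_{ab}k_{ac}}$, for distinct $a,b,c\le6$. By exchangeability, these averages are at most $Q$.
\end{proof}

\section{Comparison for the SHF and applications}\label{sec:appl}

For $\beta=\beta_\eps$, we have $4\pi/\beta_\eps^2-\log\eps^{-2}\to-\theta-c_\varrho$. Thus, for small $\eps$, \eqref{eq:range} holds with $\theta_0+|c_\varrho|+1$ in place of $\theta_0$, and the parameter \eqref{eq:Lambda} satisfies $|\log(\Lambda/\Lambda_\theta)|\lesssim1/\Lambda_\theta$. By Lemma~\ref{lem:kahane}, Theorem~\ref{thm:SHE} holds with $\Lambda_\theta$ in place of $\Lambda$. Note also that
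\begin{equation}\label{eq:loglog}
\big|\cK_{t,\eps}(x)-\log\ell(|x|\vee\eps)\big|\le C(\theta,t).
\end{equation}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:SHF}]
The fundamental solutions and the SHF all have the heat kernel as their mean. So the vague convergence of \cite{Tsa24} extends, by approximation in $L^1$, to joint convergence in law of $(Z_t^\eps(f_i))_i$ to $(\sZ_t^\theta(f_i))_i$.

By Lemma~\ref{lem:kernel}, the fields with covariances $\cK_{t,\eps}$ can be realized with independent increments as $\eps$ decreases. By Lemma~\ref{lem:moments} with $r=1$, the martingales $M_{t,\eps}(f_i)$ have bounded moments of every real order. By Theorem~\ref{thm:SHE} with $\Phi(y)=y^p$, so do the variables $Z_t^\eps(f_i)$. Hence all the limits are positive almost surely. By \eqref{eq:growth}, both integrands in \eqref{eq:main} are uniformly integrable, and we may let $\eps\downarrow0$.
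\end{proof}

\subsection{Masses of small balls}

\begin{proof}[Proof of Corollary~\ref{cor:balls}]
For $\eps<r$, write $\cK_{t,\eps}=\cK_{t,r}+J$. By Lemma~\ref{lem:kernel}, $J$ is a covariance, and
\[
J\le c_0-c_{r^2}\le\log\big(1+\log(1+r^2/|x|^2)\big).
\]
Split the Gaussian field accordingly into independent coarse and fine parts. By \eqref{eq:cv}, $|\nabla\cK_{t,r}|\le2/r$. So replacing the coarse field on $B(x_i,r)$ by its value at $x_i$, for every $i$, changes its covariance by at most $4$. By Lemma~\ref{lem:kahane}, applied conditionally on the fine part,
\[
\E\,\Phi\big((M_{t,\eps}(\mathcal U_{x_i,r}))_i\big)\asymp\E\,\Phi\big((M_{t,r}(\delta_{x_i})\,z_i)_i\big),\qquad z_i:=M^J(\mathcal U_{x_i,r}).
\]
The vector $z$ is independent of the coarse field. Lemma~\ref{lem:moments} gives $\E N(z)\le C(K)$, and hence $\E[1/N(z)]\ge1/C(K)$. By \eqref{eq:growth}, we may remove $z$ at the cost of a constant factor. Letting $\eps\downarrow0$ and using Theorem~\ref{thm:SHF} proves \eqref{eq:balls}.

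For $\Phi(y)=\prod_iy_i^{p_i}$, the right side of \eqref{eq:balls} equals
\begin{equation}\label{eq:lognormal}
\exp\Big(\frac12\sum_{i,j}p_ip_j\,\cK_{t,r}(x_i-x_j)-\frac12\sum_ip_i\,\cK_{t,r}(0)\Big).
\end{equation}
Now \eqref{eq:mixed} follows from \eqref{eq:loglog}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LLT}]
Put $X:=\log\sZ_t^\theta(\mathcal U_{0,r})+\frac v2-y$ and $\mathfrak p:=v^{-1/2}e^{-y^2/(2v)}$. For fixed $m\ge\kappa+1$, the variable $1/\cosh(mX)$ is a moderate function of the mass, with $K$ depending only on $m$. By \eqref{eq:balls}, \eqref{eq:loglog} and Lemma~\ref{lem:kahane}, we may replace $X+y$ by a centred Gaussian variable of variance $v$. Thus
\[
\E\frac1{\cosh(mX)}\asymp\mathfrak p\int_\R\frac{e^{-xy/v-x^2/(2v)}}{\cosh(mx)}\,\dd x\asymp\mathfrak p .
\]
The upper bound follows from $\mathbf 1_{\{|X|\le A\}}\le\cosh(mA)/\cosh(mX)$. For the lower bound, take expectations in
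\[
\frac1{\cosh((m+1)X)}\le\mathbf 1_{\{|X|\le A\}}+\frac{2e^{-A}}{\cosh(mX)},
\]
and choose $A$ large.
\end{proof}

\subsection{The KPZ equation and singular initial data}

\begin{proof}[Proof of Corollary~\ref{cor:KPZ}]
If $\chi=\sum_ip_i\delta_{x_i}$, apply Theorem~\ref{thm:SHE} with $f_i=\delta_{x_i}$ and $\Phi(y)=\prod_iy_i^{p_i}$. The Gaussian expectation is \eqref{eq:lognormal} with $r=\eps$, and the constant depends only on $P$, $\theta_0$ and $\varrho$.

For fixed $\eps$, the field $h$ is stationary and continuous in probability, and it has all exponential moments. So the general case follows by approximating $\chi$ with finitely supported measures of total variation at most $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
Part (1) follows from Theorem~\ref{thm:SHE} applied to $y/(1+y)$ and to $y^2/(y+a)$. The latter functions are moderate uniformly in $a>0$, and uniform integrability means that their expectations tend to $0$, uniformly in $\eps$, as $a\to\infty$.

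By Theorem~\ref{thm:SHE}, it suffices to prove (2) and (3) for the chaos, where standard arguments apply. Write $M(A):=M_{t,\eps}(\mathbf 1_Af)$. Let $q\in(0,1)$, and let $A$ have diameter at most $2r$, with $r\ge\eps$. By \eqref{eq:loglog}, the covariance on $A$ is at least the constant $(\log\ell(r)-C)_+$. Kahane's inequality \cite{Kah85} for the concave function $y^q$ gives
\begin{equation}\label{eq:frac}
\E\,M(A)^q\le C\,f(A)^q\,\ell(r)^{-q(1-q)/2}.
\end{equation}

For (2), let $p=1+q$. The Cameron--Martin formula gives
\[
\E\,M(\R^2)^p=\int f(\dd x)\,\E\Big(\int e^{\cK_{t,\eps}(x-y)}M(\dd y)\Big)^q .
\]
Split the inner integral over the sets $A_j:=\{y:\ e^j\le\ell(|x-y|\vee\eps)<e^{j+1}\}$, $j\ge0$, and use subadditivity of $y^q$. The term $j=0$ is bounded by Jensen's inequality. For $j\ge1$, a non-empty $A_j$ lies in the ball $B(x,r_j)$, where $\ell(r_j)=e^j$ and $r_j\ge\eps$. By \eqref{eq:frac}, its contribution is at most
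\[
C\,e^{jq}\,e^{-j\alpha q}\,e^{-jq(1-q)/2}=C\,e^{jq(p/2-\alpha)},
\]
which is summable when $p<2\alpha$.

For (3), take $q=2\alpha$ and $\eta>0$. There are finitely many disjoint Borel sets $A_i$, of diameters at most $r_i>0$, which carry all but $\eta$ of the mass of $f$ and satisfy $\sum_i\ell(r_i)^{-\alpha}\le\eta$. For $\eps\le\min_ir_i$, \eqref{eq:frac} and H\"older's inequality give
\[
\E\,M(\R^2)^q\le\eta^q+C\sum_if(A_i)^q\,\ell(r_i)^{-\alpha(1-q)}\le\eta^q+C\,f(\R^2)^q\,\eta^{1-q}.
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{CSZ23b}

\bibitem[BCC+26]{BCC26} Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie and N.~Zygouras. The Critical 2D KPZ Process. arXiv:2610.31614.

\bibitem[BTZ26]{BTZ26} Q.~Berger, N.~Turchi and N.~Zygouras. Fractional moments of the Stochastic Heat Flow and 2D directed polymers. arXiv:2608.13359.

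\bibitem[BM73]{BM73} D.~Blackwell and J.~B.~MacQueen. Ferguson distributions via P\'olya urn schemes. \emph{Ann. Statist.} 1 (1973).

\bibitem[CSZ17]{CSZ17} F.~Caravenna, R.~Sun and N.~Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem[CSZ23a]{CSZ23a} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233 (2023).

\bibitem[CSZ23b]{CSZ23b} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d Stochastic Heat Flow is not a Gaussian Multiplicative Chaos. \emph{Ann. Probab.} 51 (2023).

\bibitem[Che25]{Che25} Y.-T.~Chen. Stochastic motions of the two-dimensional many-body delta-Bose gas, II: Many-$\delta$ motions. arXiv:2505.01704.

\bibitem[CT25]{CT25} J.~Clark and L.-C.~Tsai. Conditional GMC within the stochastic heat flow. arXiv:2507.16056.

\bibitem[GN25]{GN25} S.~Ganguly and K.~Nam. Sharp moment and upper tail asymptotics for the critical 2d Stochastic Heat Flow. Preprint, 2025.

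\bibitem[GN26]{GN26} S.~Ganguly and K.~Nam. Logarithmic intermittency of the critical 2D SHF. arXiv:2608.12270.

\bibitem[GQ24]{GQ24} Y.~Gu and J.~Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465.

\bibitem[GT26]{GT26} Y.~Gu and L.-C.~Tsai. Log log fluctuations of the Stochastic Heat Flow. arXiv:2603.03246.

\bibitem[Hua26]{Hua26} J.~Huang. Fractional moments of small-ball masses for the Stochastic Heat Flow. arXiv:2608.01141.

\bibitem[Jas55]{Jas55} R.~Jastrow. Many-body problem with strong forces. \emph{Phys. Rev.} 98 (1955).

\bibitem[Kah85]{Kah85} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem[Kha59]{Kha59} R.~Z.~Khasminskii. On positive solutions of the equation $\mathfrak Au+Vu=0$. \emph{Theory Probab. Appl.} 4 (1959).

\bibitem[LW26]{LW26} X.-M.~Li and T.-C.~Wang. Near-optimal bounds for the critical 2d SHF and the delta-Bose gas. arXiv:2611.03191.

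\bibitem[LX26]{LX26} Z.~Liu and Z.~Xie. Moments comparison inequalities for Critical 2d Stochastic Heat Flow, polymers and GMC. arXiv:2609.12820.

\bibitem[LZ24]{LZ24} Z.~Liu and N.~Zygouras. On the moments of the mass of shrinking balls under the Critical 2d Stochastic Heat Flow. Preprint, 2024.

\bibitem[RV14]{RV14} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).

\bibitem[SSV12]{SSV12} R.~Schilling, R.~Song and Z.~Vondra\v cek. \emph{Bernstein Functions}. Second edition, De Gruyter, 2012.

\bibitem[Tsa24]{Tsa24} L.-C.~Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

\end{thebibliography}

\end{document}
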